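# Flip dynamics on fortresses and two-periodic Aztec diamonds: Exponential slowdown at a smooth facet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the local flip chain for uniformly random perfect matchings of the fortress, the standard $n\times n$ region of the square–octagon lattice. The analogous chains for domino and lozenge tilings mix in polynomial time. On the fortress slow mixing has been expected, but proofs required a strongly biased measure. We show that $e^{cn}\le T_{\rm MIX}\le e^{n/c}$ for the uniform measure. The same bounds hold for domino tilings of the two-periodic Aztec diamond at every nonuniform choice of the weight. The lower bound comes from a smooth facet at the center, whose mean height is confined near a translate of the integers except with probability $e^{-cn}$. We prove this by a length-versus-area estimate, like that for low-temperature Solid-On-Solid surfaces, in a determinantal loop expansion. The upper bound holds for all edge weights bounded above and below.

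## 1. Introduction

The *fortress* is a finite piece of the square–octagon lattice, whose perfect matchings are also known as diabolo tilings [18]. We define it together with its close relative, the Aztec diamond. Divide $[0,n]^2$ into unit *cells*, colored as a checkerboard, and in each cell draw the 4-cycle through the midpoints of its sides. The union of these cycles is the Aztec diamond graph $\mathsf A_n$. To obtain the fortress $\mathsf F_n$, select one color. In each cell of that color, shrink the 4-cycle and attach its vertices to the four midpoints by new edges, called *legs*.

Given edge weights $\nu_e>0$ on either graph, a perfect matching $M$ has probability
$$\pi(M)=\frac{\nu(M)}{Z},\qquad \nu(M)=\prod_{e\in M}\nu_e. \tag{1.1}$$
If $M$ contains every second edge around a bounded face, exchanging these edges for the others is called a *flip*. The flip chain, or Glauber dynamics, picks a bounded face uniformly. If the face can be flipped, the chain chooses between the two matchings in proportion to their weights. We write $T_{\rm MIX}$ for its total variation mixing time.

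For uniform domino and lozenge tilings, $T_{\rm MIX}$ is polynomial by the work of Luby, Randall and Sinclair [17] and Randall and Tetali [19]. Much finer estimates are now available [1, 15, 21]. On the fortress the same chain appears to be very slow. Bhakta and Randall [5] took up this problem and proved exponential lower bounds for weighted versions of the model, with weights far enough from uniform. To our knowledge, no superpolynomial bound was known for the uniform measure. Our main result settles that case, with a matching upper bound.

**Theorem 1.** *There is $c>0$ such that, for all large $n$, the flip chain for uniform perfect matchings of $\mathsf F_n$ satisfies*
$$e^{cn}\le T_{\rm MIX}\le e^{n/c}. \tag{1.2}$$

The proof needs no small parameter and covers two whole families of weights. The *two-periodic* Aztec diamond has weight $a$ on the edges in cells of one color and weight $1$ on the others. The *weighted* fortress has weight $\lambda$ on the edges of the 4-cycles and weight $1$ on the legs.

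**Theorem 2.** *The bounds (1.2) hold for the two-periodic Aztec diamond whenever $a\ne1$, and for the weighted fortress whenever $\lambda\neq2^{-1/2}$, with $c$ depending on the weight. At the exceptional values, $T_{\rm MIX}$ is at most polynomial in $n$.*

The case $a=1$ is the result of [17, 19] quoted above.

### 1.1. Metastability and the smooth facet

A matching is encoded by an integer height function on the faces (Section 2.1). For $a\neq1$, the center of the Aztec diamond lies in the smooth, or gas, phase of Kenyon, Okounkov and Sheffield [14]; see [7, 9]. There the surface forms a flat facet, which is surrounded by a rough region. The height of the facet is itself random. For a large class of periodic weights, Berggren and Nicoletti [4] showed that it is asymptotically a discrete Gaussian variable.

The usual heuristic for slow mixing is that the facet can change its height only when a level line sweeps across it. Convergence in law does not tell us how unlikely the intermediate states are. The next theorem supplies that estimate.

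Call the interior integer points of $[0,n]^2$ *nodes*. Each node is identified with the face containing it, a square in $\mathsf A_n$ and an octagon in $\mathsf F_n$. The remaining bounded faces are the *cell faces*.

**Theorem 3.** *Take nonexceptional weights as in Theorem 2, and fix $0<\varepsilon\le\frac18$. There is $c>0$ with the following property. For all large $n$ there are a square $\Lambda$ of nodes, of side at least $cn$, and a real number $\alpha$, such that the mean height $\bar h$ over $\Lambda$ satisfies*
$$\pi\big(\operatorname{dist}(\bar h-\alpha,\mathbb Z)\ge\varepsilon\big)\le e^{-cn}, \tag{1.3}$$
$$cn^{-11}\le\pi\big(\bar h<\alpha+\tfrac12\big)\le1-cn^{-11}. \tag{1.4}$$

The lower bound on mixing therefore applies to every reversible chain whose steps change the node heights by a total of at most $|\Lambda|/4$. Updating whole rows or columns of faces does not help.

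### 1.2. Methods

**Equilibrium estimates.** Our main estimate has an analogue in the analysis by Caputo, Lubetzky, Martinelli, Sly and Toninelli [6] of the Solid-On-Solid surface above a wall. They bound the probability of a level loop $\gamma$ by an expression of the form
$$\exp\big(-\beta|\gamma|+\mu\operatorname{area}(\gamma)\big).$$
In a box of side $L$, area is at most $L|\gamma|/4$. A pressure $\mu$ below a small multiple of $1/L$ therefore cannot overcome the cost of length, and the surface stays at one level for a time $e^{cL}$.

In [6] the pressure comes from the wall. We insert a pressure as a probe, and allow it to be complex. A Peierls bound for level loops is known for small $a$ [2], but the uniform fortress corresponds to $a=\frac12$. We instead prove a length-versus-area estimate for the closed walks in the expansion of a Kasteleyn determinant. These walks have a positive cost per unit length for every $a\ne1$. The estimate controls the first $cn$ Fourier coefficients of the law of $\bar h$ modulo $1$, which gives (1.3).

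We also need the inverse Kasteleyn matrix to exponential accuracy on a macroscopic box. Exact formulas for it go back to [7, 8]. The one we derive is a variant of those of Duits and Kuijlaars [9] and Berggren and Duits [3].

**Equilibration times: Lower bounds.** A bottleneck also requires that at least two heights of the facet occur. We compute one correlation between opposite sides of the diamond. We then use the FKG inequality to produce a loop around the center in the superposition of two independent matchings, in the spirit of Sheffield [20].

**Equilibration times: Upper bounds.** As in [6], we look for canonical paths whose cost is concentrated along a curve of linear length. We start from the Jerrum–Sinclair paths [11] through near-perfect matchings. Each state is repaired along a path of length $O(n)$, and the resulting moves are carried out by flips along a front of length $O(n)$.

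### 1.3. Related open problems

**The exponential rate.** Our two constants do not match, and we do not prove that $n^{-1}\log T_{\rm MIX}$ converges.

**Other periodic weights.** We expect (1.2) for every periodic weighting of the Aztec diamond with a smooth facet. The upper bound is covered by Proposition 5.1. The lower bound uses the two-periodic structure.

## 2. Definitions and tools

Constants $c,C>0$ depend only on the weights, and on $\varepsilon$ where it appears. They may change from line to line. Throughout, $n$ is large, distances are in the sup norm, and $\mathrm i=\sqrt{-1}$.

Let $\mathtt{gap}$ be the spectral gap of the chain and $T_{\rm REL}=1/\mathtt{gap}$. A heat-bath chain has nonnegative spectrum, and here $\min\pi\ge e^{-Cn^2}$. Hence [16, Chapter 12]
$$c(T_{\rm REL}-1)\le T_{\rm MIX}\le Cn^2\,T_{\rm REL}. \tag{2.1}$$

### 2.1. Heights and flips

Color the midpoints of horizontal cell sides white and those of vertical sides black. This extends to a proper coloring of $\mathsf F_n$. Orient each edge $e$ from white to black, and let $e_L,e_R$ be the faces on its left and right. Fix a reference perfect matching $M_0$. The *height function* $h$ of $M$ vanishes on the outer face and satisfies
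$$h(e_L)-h(e_R)=\mathbf 1_M(e)-\mathbf 1_{M_0}(e). \tag{2.2}$$
An integer function vanishing on the outer face is a height function exactly when $h(e_L)-h(e_R)+\mathbf 1_{M_0}(e)\in\{0,1\}$ for all $e$. A flip changes $h$ by $\pm1$ at one face.

These constraints are preserved by pointwise maxima and minima, and $\log\nu(M)$ is affine in $h$. Thus $\pi$ satisfies the FKG inequality [10]. So does the law of $(h,-h')$, where $h,h'$ are the heights of two independent samples $M,M'$. We write $\mathbb P,\mathbb E$ for this pair and put $\Delta=h-h'$.

The set $M\triangle M'$ is a union of vertex-disjoint loops. Exchanging $M$ and $M'$ along one loop preserves $\nu(M)\nu(M')$. Given the loops, $\Delta$ is therefore the sum of the indicators of their interiors, with independent fair signs. In particular,
$$\mathbb E\,\Delta(x)\Delta(y)=\mathbb E\,\#\{\text{loops surrounding both }x\text{ and }y\}\ge0. \tag{2.3}$$

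Call a real function $H$ on the bounded faces *adapted* to $M$ if, for each edge $e$ between two bounded faces, $H(e_L)-H(e_R)$ is positive when $e\in M$ and negative otherwise. Such functions exist. All vertices off the outer face have the same degree $d\in\{3,4\}$, so the increments $\mathbf 1_M(e)-1/d$ define one.

**Lemma 2.1.** *Let $M,M'$ have heights $h$ and $h+\mathbf 1_S$, and let $H$ be adapted to $M$. Raising the faces of $S$ one at a time, in nondecreasing order of $H$, is a sequence of flips from $M$ to $M'$.*

*Proof.* At an intermediate stage, the constraint at $e$ can fail only if exactly one of $e_L,e_R$ has been raised. If the other face is not in $S$, the increment across $e$ is that of $M'$. Otherwise the raised face has the smaller value of $H$. It is then $e_R$ if $e\in M$, and $e_L$ if $e\notin M$. In both cases the constraint holds. ∎

### 2.2. From the fortress to the Aztec diamond

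The first assertion below is the classical urban renewal transformation [18].

**Lemma 2.2.** *Compare the fortress of weight $\lambda$ with the Aztec diamond having weight $1/(2\lambda)$ in the selected cells and $\lambda$ in the others. For suitable reference matchings, their node heights have the same law. Their spectral gaps agree up to a factor $Cn^2$.*

*Proof.* Let $\omega$ record, for each midpoint, the cell in which it is matched. By (2.2), $\omega$ determines the node heights and conversely. Choose reference matchings with the same $\omega$.

In either graph, a cell covers no midpoint, two consecutive midpoints, or all four. A 4-cycle with edge weight $t$ gives these cases total weights $(1,t,2t^2)$. A cell with legs gives them weights $(2\lambda^2,\lambda,1)$, which is the same triple for $t=1/(2\lambda)$, multiplied by $2\lambda^2$. So $\omega$ has the same law in both models.

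Given $\omega$, the cells are independent. Each has either one state, or two equally likely states exchanged by a flip. The chain restricted to a fixed $\omega$ therefore has gap at least $cn^{-2}$. Let $\bar g$ be the gap of the projected chain on $\omega$. The decomposition theorem [12, Theorem 1] bounds the gap of a reversible chain below by an absolute constant times the product of the projected gap and the smallest restricted gap, the latter truncated at $1$. Testing on functions of $\omega$ gives a bound in the other direction. Thus
$$cn^{-2}\bar g\le\mathtt{gap}\le\bar g.$$

It remains to compare the two projected chains. Each can only change one node height by $1$, and each such transition has probability at most $Cn^{-2}$.

Conversely, let $\omega'$ be an admissible state obtained by raising a node $x$ of $\omega$. Taking a minimum and a maximum, we find height functions $h\le h'$ over $\omega,\omega'$. Apply Lemma 2.1 to the successive functions $(h+k)\wedge h'$, $k\ge0$. This joins $h$ to $h'$ by upward flips, exactly one of which is at a node, namely $x$. The availability of that flip depends only on $\omega$ and the states of the four cells around $x$. Given $\omega$, it is thus available with probability at least $\frac1{16}$. The projected transition has probability at least $cn^{-2}$ in both models, so their Dirichlet forms are comparable. ∎

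From now on we work on $\mathsf A_n$. Rescaling all the weights does not affect $\pi$. For two-periodic weights we may therefore give the edges in the cell $[p-1,p]\times[q-1,q]$ the weight
$$t_{pq}=\exp\big((-1)^{p+q}\theta/2\big).$$
The nonexceptional cases are those with $\theta\ne0$. Put $\kappa=\cosh\theta>1$ and $s=\sinh\theta$.

### 2.3. The Kasteleyn matrix

Write $w_{pq}=(p-\frac12,q)$ for the white vertices and $b_{pq}=(p,q-\frac12)$ for the black ones. On the infinite lattice, define an operator from black to white functions by
$$(Kf)(p,q)=t_{p,q+1}\big(f(p,q+1)+f(p-1,q+1)\big)-t_{pq}\big(f(p,q)-f(p-1,q)\big). \tag{2.4}$$
Let $K_n$ be its restriction to $\mathsf A_n$. The black vertices of $\mathsf A_n$ have $0\le p\le n$, $1\le q\le n$, and the white ones have $1\le p\le n$, $0\le q\le n$.

Every bounded face has one negative edge, so $K_n$ is a Kasteleyn matrix. We use three standard facts [13]. All perfect matchings contribute with the same sign to $\det K_n$. The moduli of the entries of $K_n^{-1}$ do not depend on the choice of Kasteleyn signs. Finally, for distinct edges $wb$ and $w'b'$,
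$$\operatorname{Cov}\big(\mathbf 1_M(wb),\mathbf 1_M(w'b')\big)=-K(w,b)K(w',b')\,K_n^{-1}(b,w')K_n^{-1}(b',w). \tag{2.5}$$

The following estimates are proved in Section 6.

**Proposition 2.3.** *Let $\theta\ne0$.*

*(i) The operator $K$ has a bounded inverse $G$ on $\ell^2$. There is $\delta\in(0,\frac14)$ such that $|K_n^{-1}(b,w)-G(b,w)|\le e^{-cn}$ whenever $b$ and $w$ are within distance $\delta n$ of the center.*

*(ii) There is a white vertex $w^*$ on the top side such that $|K_n^{-1}(b_{p1},w^*)|\ge c/n$ for all $0\le p\le n$.*

## 3. Equilibrium results

Let $r=\lfloor\delta n/7\rfloor$. A *central box* is an $r\times r$ square of nodes lying within distance $6r$ of the center. For such a box, set
$$X_\Lambda=r^{-2}\sum_{x\in\Lambda}\Delta(x).$$

**Proposition 3.1.** *For every $0<\varepsilon\le\frac18$ and every central box, $\mathbb P(\operatorname{dist}(X_\Lambda,\mathbb Z)\ge\varepsilon)\le e^{-cn}$.*

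**Proposition 3.2.** *Some central box satisfies $\mathbb P(|X_\Lambda|>\frac14)\ge cn^{-11}$.*

*Proof of Theorem 3 given Propositions 3.1 and 3.2.* Take the box of Proposition 3.2, so that $X_\Lambda=\bar h-\bar h'$. By Proposition 3.1 and Fubini's theorem, some value $\alpha$ of $\bar h'$ satisfies (1.3).

Let $k=\lfloor\bar h-\alpha+\frac12\rfloor$, and define $k'$ likewise from $\bar h'$. Outside an event of probability $2e^{-cn}$, the equality $k=k'$ implies $|X_\Lambda|\le\frac14$. Hence $\mathbb P(k\ne k')\ge cn^{-11}$. If $k_0$ is a median of $k$, one of the events $\{k<k_0\}$ and $\{k>k_0\}$ therefore has probability between $cn^{-11}$ and $\frac12$. Adding a suitable integer to $\alpha$ gives (1.4). Lemma 2.2 transfers the result to the fortress. ∎

### 3.1. Length against area

Both propositions rest on the next lemma.

**Lemma 3.3.** *There is $\varepsilon_0>0$ such that, for any central boxes $\Lambda_1,\Lambda_2$, there is an even analytic function $\Psi$ on $\{z\in\mathbb C^2:|z_1|,|z_2|\le\varepsilon_0r\}$ with the following properties.*

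*(i) At integer points $m$ of this domain,*
$$\mathbb E\exp\big(2\pi\mathrm i(m_1X_{\Lambda_1}+m_2X_{\Lambda_2})\big)=e^{\Psi(m)}+O(e^{-cn}).$$

*(ii) $|\Psi(z_1,0)|\le C|z_1|^2/r$.*

*(iii) If the boxes are at distance at least $r$, then $\Psi(z)=\Psi(z_1,0)+\Psi(0,z_2)+O(e^{-cn})$.*

**Reader's Guide.** The mean height is not a function of the dimers near the center, since it is measured from the boundary. Its value modulo $1$ is such a function, because heights are integers. At integer frequencies we can therefore replace $K_n^{-1}$ by $G$. The resulting expansion makes sense at complex frequencies too. Frequency $z$ corresponds to a pressure of order $|z|/r^2$, so a threshold $1/r$, like that in [6], allows frequencies of order $r$.

*Proof.* Put $|z|=\max(|z_1|,|z_2|)$, and define a function on faces by
$$\phi_z=2\pi r^{-2}(z_1\mathbf 1_{\Lambda_1}+z_2\mathbf 1_{\Lambda_2}).$$

*Step 1: the walk weights.* Let $A$ be a complex 1-form on the infinite lattice whose counterclockwise circulation around each face $f$ is $\phi_z(f)$ modulo $2\pi$. Write $A(wb)$ for its value from white to black, and set $K_A(w,b)=K(w,b)e^{\mathrm iA(wb)}$. Define $P_A$ by
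$$K_{-A}^{\mathsf T}K_A=4\kappa(I-P_A). \tag{3.1}$$
The diagonal of the left side is $2e^\theta+2e^{-\theta}=4\kappa$, so $P_A$ has zero diagonal. Each row of $P_A$ has two kinds of entries.

- Four correspond to straight paths of two edges. They equal $\pm(4\kappa)^{-1}e^{\mathrm i\int A}$, with the integral taken along the path.
- Four join opposite corners of a face $f$. By (2.4), the two routes around $f$ cancel when $A=0$. These entries equal $O(1)\,(1-e^{\pm\mathrm i\phi_z(f)})\,e^{\mathrm i\int A}$, with the integral taken along one fixed route.

For a rooted closed walk $\gamma$ with $\ell$ such steps, let $W_z(\gamma)$ be the product of the entries of $P_A$ along it. The phases combine into
$$\exp\Big(\mathrm i\sum_f\phi_z(f)\operatorname{wind}(\gamma,f)\Big).$$
Thus $W_z(\gamma)$ does not depend on the choice of $A$, and it is entire in $z$. Since $P_A^{\mathsf T}=P_{-A}$, reversing $\gamma$ amounts to changing the sign of $z$.

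*Step 2: convergence.* Along a horizontal row of nodes, the winding number is bounded by the number of visits of $\gamma$ to that line. At most $C\min(\ell,r)$ nodes of $\Lambda_1\cup\Lambda_2$ in the row have nonzero winding number. Summing over rows gives the isoperimetric bound
$$\sum_{f\in\Lambda_1\cup\Lambda_2}|\operatorname{wind}(\gamma,f)|\le C\ell\min(\ell,r). \tag{3.2}$$
Consider closed walks of length $\ell$ with a given root. Separating those that use only straight steps from the others, we obtain
$$\begin{aligned}\sum_\gamma|W_z(\gamma)-W_0(\gamma)|&\le\big(\kappa^{-1}+C|z|r^{-2}\big)^\ell\exp\big(C|z|\ell\min(\ell,r)r^{-2}\big)-\kappa^{-\ell}\\&\le C|z|r^{-2}\ell^2\kappa^{-\ell/2}.\end{aligned} \tag{3.3}$$
The last inequality holds for $|z|\le\varepsilon_0r$ once $\varepsilon_0$ is small compared with $\log\kappa$.

Define
$$\Psi(z)=-\sum_{\ell\ge1}\frac1\ell\sum_{|\gamma|=\ell}\big(W_z(\gamma)-W_0(\gamma)\big).$$
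A walk can depend on $z_j$ only if its root is within distance $C\ell$ of $\Lambda_j$, and there are at most $Cr^2\ell^2$ such roots. By (3.3), the series converges uniformly and $|\Psi(z)|\le C|z|$. It is even by reversal of walks. The Schwarz lemma, applied to the double zero of $\Psi(\cdot,0)$ at the origin, gives (ii). If the boxes are at distance at least $r$, only walks with $\ell\ge cr$ depend on both variables. Summing (3.3) over these walks gives (iii).

*Step 3: integer frequencies.* Let $z=m$ be an integer point. Fix $x_0\in\Lambda_1$, and subtract $2\pi(m_1+m_2)$ from $\phi_m(x_0)$. The resulting function $\tilde\phi$ has sum zero. It is therefore the circulation of a real 1-form $A$ supported within distance $\delta n$ of the center. By (2.2) and the integrality of $h(x_0)$,
$$\sum_f\phi_m(f)h(f)\equiv\sum_f\tilde\phi(f)h(f)=\sum_eA(e)\big(\mathbf 1_M(e)-\mathbf 1_{M_0}(e)\big)\pmod{2\pi}.$$
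Let $V=K_A-K$, an operator of finite rank. By Kasteleyn's theorem and the independence of $M,M'$, the expectation in (i) equals $|\det(I+VK_n^{-1})|^2$.

Since $A$ is real, $P_A$ is Hermitian. Its absolute row sums give $\|P_A\|\le\kappa^{-1}+C/r\le\kappa^{-1/2}$. By (3.1), the operator $I+VG=K_AG$ is bounded below. As a finite-rank perturbation of the identity, it then has an inverse of norm at most $C$.

Only the central entries of $K_n^{-1}$ enter the determinant. By Proposition 2.3(i), the central block of $K_n^{-1}-G$ has trace norm at most $e^{-cn}$. Consequently,
$$\det(I+VK_n^{-1})=\det(I+VG)\big(1+O(e^{-cn})\big).$$
Finally, $GG^*=(K^*K)^{-1}$, so
$$|\det(K_AG)|^2=\det\big((I-P_A)(I-P_0)^{-1}\big)=\exp\Big(-\sum_{\ell\ge1}\frac{\operatorname{tr}(P_A^\ell-P_0^\ell)}{\ell}\Big)=e^{\Psi(m)}.$$
All determinants here are of finite-rank perturbations of the identity. The expectation in (i) is at most $1$, so the relative error is also an additive error. ∎

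### 3.2. Proof of Proposition 3.1

Apply Lemma 3.3 with $\Lambda_1=\Lambda$, and put $F(z)=e^{\Psi(z,0)}$. Let $B=2/\varepsilon$ and $k=\lfloor c'r\rfloor$, where $c'>0$ will be chosen small. Expanding the sine and using Lemma 3.3(i),
$$\mathbb E\sin^{2k}(\pi X_\Lambda)=4^{-k}\sum_{|m|\le k}(-1)^m\binom{2k}{k+m}F(m)+O(e^{-cn}).$$
The error term does not depend on $k$, because the absolute values of the coefficients sum to $1$.

Up to sign, the sum over $m$ is the central difference of $F$ of order $2k$. It is therefore bounded in modulus by the maximum of $|F^{(2k)}|$ on $[-k,k]$. Cauchy's estimate on discs of radius $Bk$, together with Lemma 3.3(ii), bounds the first term on the right by
$$4^{-k}\frac{(2k)!}{(Bk)^{2k}}\exp\big(C(B+1)^2k^2/r\big)\le B^{-2k}4^k=\varepsilon^{2k},$$
provided $c'$ is small.

If $\operatorname{dist}(X_\Lambda,\mathbb Z)\ge\varepsilon$, then $|\sin(\pi X_\Lambda)|\ge2\varepsilon$. By Markov's inequality, this event has probability at most $4^{-k}+C(2\varepsilon)^{-2k}e^{-cn}$. Decreasing $c'$ if necessary completes the proof. ∎

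### 3.3. Proof of Proposition 3.2

We first find a correlation across the facet that is not exponentially small.

**Lemma 3.4.** *There are central boxes $\Lambda_1,\Lambda_2$ at distance at least $r$, and nodes $x\in\Lambda_1$, $y\in\Lambda_2$, with $\mathbb E\,\Delta(x)\Delta(y)\ge cn^{-5}$.*

*Proof of Proposition 3.2 given Lemma 3.4.* Write $X_j=X_{\Lambda_j}$. All the correlations in (2.3) are nonnegative, so
$$\mathbb EX_1X_2\ge cn^{-9}. \tag{3.4}$$
Fix a smooth odd function $g$ of period $1$ with $g(t)=t$ for $|t|\le\frac14$. Truncating its Fourier series at $|m|\le\varepsilon_0r$ causes a uniform error $O(n^{-10})$. Parts (i) and (iii) of Lemma 3.3 then give
$$\mathbb E\,g(X_1)g(X_2)=\Big(\sum_{|m|\le\varepsilon_0r}\hat g(m)e^{\Psi(m,0)}\Big)\Big(\sum_{|m|\le\varepsilon_0r}\hat g(m)e^{\Psi(0,m)}\Big)+O(n^{-10}).$$
Both sums vanish, since $\hat g$ is odd and $\Psi$ is even. As $|X_j|\le Cn$, it follows that
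$$\mathbb EX_1X_2\le Cn^{-10}+Cn^2\big(\mathbb P(|X_1|>\tfrac14)+\mathbb P(|X_2|>\tfrac14)\big).$$
Comparison with (3.4) shows that one of the two boxes has the required property. ∎

*Proof of Lemma 3.4.* The half-turn about the center preserves the weights, the vertex colors and the orientation. It therefore preserves the law of $\Delta$. Denote it by $*$, and let $o$ be the face containing the center.

Take $w^*$ from Proposition 2.3(ii). Let $w$ be its image on the bottom side, $e=wb$ an edge at $w$, and $u$ the cell face bordered by $e$. By symmetry,
$$|K_n^{-1}(b^*,w)|=|K_n^{-1}(b,w^*)|\ge c/n.$$
The edge $e$ also borders the outer face. Thus $\Delta(u)=\pm(\mathbf 1_M(e)-\mathbf 1_{M'}(e))$, and any loop surrounding $u$ contains $e$. There is at most one such loop, and no other loop surrounds it. By (2.3) and (2.5),
$$\varpi:=\mathbb P(\text{a loop surrounds both }u\text{ and }u^*)\ge cn^{-2}.$$

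Given this event, the loop has positive sign with probability $\frac12$. The faces touching it from the inside then all have $\Delta=1$, since loops are vertex-disjoint. These faces form a connected set in the dual graph and include $u$ and $u^*$. So with probability at least $\varpi/2$ there is a dual path from $u$ to $u^*$ in $\{\Delta\ge1\}$.

The edges $e,e^*$ divide the boundary cycle of $\mathsf A_n$ into a left and a right arc. Let $\mathcal L$ be the event that some dual path from $u$ to $u^*$ in $\{\Delta\ge1\}$ meets every dual path from $o$ that exits through the left arc. Define $\mathcal R$ in the same way using the right arc. By planarity, every path from $u$ to $u^*$ has at least one of these two properties. The half-turn exchanges the two events, so each has probability at least $\varpi/4$. Both are increasing in $(h,-h')$, and the FKG inequality gives
$$\mathbb P(\mathcal L\cap\mathcal R)\ge cn^{-4}.$$

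On $\mathcal L\cap\mathcal R$ there is a loop $\gamma$ around $u$. The faces just outside $\gamma$ have $\Delta=0$, so both witnessing paths stay inside $\gamma$. Every dual path from $o$ to the outer face meets one of them. Hence $\gamma$ surrounds $o$.

The interior of $\gamma$ is connected in the dual graph and contains $o$ and $u$. Dual paths alternate between nodes and cell faces. The interior therefore contains a node $x$ within distance $1$ of the center, and a node $y$ whose distance from the center lies in $[4r,4r+1)$. There are $O(n)$ such pairs, so one of them is surrounded by a common loop with probability at least $cn^{-5}$. Apply (2.3), and take any $r\times r$ squares of nodes containing $x$ and $y$. ∎

## 4. Lower bounds on equilibration times

*Proof of the lower bounds in Theorems 1 and 2.* Apply Theorem 3 with $\varepsilon=\frac18$, and let $\mathcal S=\{\bar h<\alpha+\frac12\}$. Consider any chain reversible for $\pi$ whose steps change $\bar h$ by at most $\frac14$. The flip chain is one, on either graph.

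A step out of $\mathcal S$ must start from a matching with $\bar h-\alpha\in[\frac14,\frac12)$. Using $\mathbf 1_{\mathcal S}$ in the variational formula for the gap, and then (1.3) and (1.4), we get
$$\mathtt{gap}\le\frac{\pi\big(\bar h-\alpha\in[\frac14,\frac12)\big)}{\pi(\mathcal S)\pi(\mathcal S^c)}\le Cn^{11}e^{-cn}.$$
The bound on $T_{\rm MIX}$ follows from (2.1). ∎

## 5. Upper bounds on equilibration times

**Proposition 5.1.** *Give the edges of $\mathsf A_n$ arbitrary weights in $[B^{-1},B]$. Then the flip chain has $T_{\rm REL}\le e^{Cn}$, with $C=C(B)$.*

Together with Lemma 2.2 and (2.1), this gives the upper bound in (1.2). At $\lambda=2^{-1/2}$, the Aztec weights in Lemma 2.2 are uniform. The polynomial mixing time of the uniform domino flip chain [17, 19] then transfers to the fortress in the same way. Theorems 1 and 2 thus follow once Propositions 5.1 and 2.3 are proved.

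### 5.1. Proof of Proposition 5.1

Call a set of edges *thin* if it is contained in a connected set of at most $Cn$ edges. A bounded union of thin sets is thin, with a larger constant, because $\mathsf A_n$ has diameter $O(n)$. For each fixed constant there are $e^{O(n)}$ thin sets. Two matchings that differ on a thin set have weights within a factor $e^{O(n)}$ of each other.

A matching is *near-perfect* if it leaves exactly two vertices uncovered.

**Lemma 5.2.** *Every near-perfect matching of $\mathsf A_n$ has an augmenting path of length at most $Cn$.*

**Lemma 5.3.** *Let $M,M'$ be perfect matchings with $M\triangle M'$ thin. They are joined by at most $Cn^3$ flips, through matchings that each differ from $M$ on a thin set.*

*Proof of Proposition 5.1 given the lemmas.* Let $\mathcal N$ be the set of perfect and near-perfect matchings. Lemma 5.2 assigns to each $Y\in\mathcal N$ a perfect matching $\hat Y$ with $Y\triangle\hat Y$ thin. We take $\hat Y=Y$ if $Y$ is perfect. Counting preimages,
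$$\sum_{Y\in\mathcal N}\nu(Y)\le e^{Cn}Z. \tag{5.1}$$

We recall the construction of [11]. Fix an ordering of the cycles of $\mathsf A_n$ and a starting vertex on each. Given perfect matchings $I,J$, process the cycles of $I\triangle J$ in order. On a cycle $v_1,\dots,v_{2k}$ with $v_1v_2\in I$, first delete $v_1v_2$. Then replace $v_3v_4$ by $v_2v_3$, replace $v_5v_6$ by $v_4v_5$, and so on. Finally add $v_{2k}v_1$. This gives a sequence $(Y_t)$ in $\mathcal N$ from $I$ to $J$, with $O(n^2)$ terms, in which consecutive terms differ by at most two edges.

Suppose $Y_t=Y$. The multiset $I+J-Y$ has degree $2$ at the vertices missed by $Y$ and degree $1$ elsewhere. Deleting at most two edges turns it into some $Y^\dagger\in\mathcal N$, and
$$\nu(I)\nu(J)\le C\nu(Y)\nu(Y^\dagger).$$
From $Y$, $Y^\dagger$ and the deleted edges we recover $I+J$. The index $t$ then tells us which cycles have been processed. This determines $(I,J)$ up to two choices on the current cycle. By (5.1),
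$$\sum_{(I,J)\text{ whose sequence visits }Y}\pi(I)\pi(J)\le e^{Cn}\,\nu(Y)/Z. \tag{5.2}$$

Now join each $\hat Y_t$ to $\hat Y_{t+1}$ by Lemma 5.3. After erasing repetitions, this gives a path $\Gamma_{IJ}$ of at most $Cn^5$ flips from $I$ to $J$. Each matching $M$ on it differs from some $Y_t$ on a thin set. For a given $M$ there are at most $e^{Cn}$ candidates for $Y_t$, each of weight at most $e^{Cn}\nu(M)$. Summing (5.2) over them,
$$\sum_{I,J:\ M\in\Gamma_{IJ}}\pi(I)\pi(J)\le e^{Cn}\pi(M).$$
Every flip has probability at least $cn^{-2}$. The canonical path inequality [16, Chapter 13] therefore gives
$$T_{\rm REL}\le\max_M\frac{Cn^2}{\pi(M)}\sum_{I,J:\ M\in\Gamma_{IJ}}|\Gamma_{IJ}|\,\pi(I)\pi(J)\le e^{Cn}.\qquad∎$$

### 5.2. Short repairs: Proof of Lemma 5.2

Let $w,b$ be the uncovered white and black vertices. Direct matching edges from black to white and all other edges from white to black. It suffices to find a directed walk of length $O(n)$ from $w$ to $b$.

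Starting at $w$, alternately take the northeast edge $w_{pq}\to b_{p,q+1}$ and the matching edge at the black vertex reached. The first northeast edge is not in the matching. By induction no later one is, since each black vertex is the northeast neighbor of only one white vertex.

The white vertex following $w_{pq}$ is $w_{p+1,q}$, $w_{p,q+1}$ or $w_{p+1,q+1}$, so $p+q$ increases. The northeast edge exists in $\mathsf A_n$ whenever $q<n$. Within $O(n)$ steps we therefore reach either $b$ or the top side. Using southwest edges, we likewise reach either $b$ or the bottom side.

Exchange the two coordinates and the two colors, and repeat the argument from $b$. Unless we have already found the required walk, we obtain directed paths of length $O(n)$ into $b$ from the left and right sides. The paths out of $w$ join the top to the bottom, and the paths into $b$ join the left to the right. By planarity they share a vertex, and concatenating there gives the walk. ∎

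### 5.3. A short front: Proof of Lemma 5.3

There are $O(n)$ loops in $M\triangle M'$, and we reverse them one at a time. It is enough to treat a single loop. Exchanging $M$ and $M'$ if necessary, assume that their heights are $h$ and $h+\mathbf 1_S$, where $S$ is the interior of the loop.

Let $M_1$ be the perfect matching of the infinite lattice formed by the edges $w_{pq}b_{p,q+1}$. Each edge of $\mathsf A_n$ separates the center of a cell from one of its corners. Define $H_0,H_1$ on these centers and corners by prescribing the increments
$$\mathbf 1_M(e)-\mathbf 1_{M_1}(e)\qquad\text{and}\qquad\mathbf 1_{M_1}(e)-\tfrac14,$$
respectively, as in (2.2). For $0<\epsilon<1$, the function $H=H_0+\epsilon H_1$ is adapted to $M$. For small $\epsilon$, it orders the faces lexicographically by $(H_0,H_1)$. Raise $S$ in this order, using Lemma 2.1. This takes $O(n^2)$ flips.

At any stage, the current matching differs from $M$ only on the loop and on the edge boundary of an initial segment of the order. For some $k$ and $t$, each edge of that boundary either bounds $\{H_0<k\}$, or bounds $\{H_0\le k\}$, or borders a face with $|H_1-t|\le1$. We check that these three edge sets are thin.

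The matching $M_1$ matches every white vertex in the cell above it and every black vertex in the cell to its left. Hence the increments of $H_0$ between horizontally adjacent integer points have a fixed sign, and the same holds vertically. The sublevel sets of $H_0$ on the integer points are thus bounded by monotone staircases.

Across an edge outside $M_1$, the function $H_0$ is at least as large on the left as on the right. Each cell has three such edges, and its center lies to the left of one and to the right of another. So the value at the center lies between the values at two of the corners. The first two edge sets are therefore confined to the cells along two staircases.

Finally, $H_1$ is within a bounded distance of a linear function with gradient $(\pm\frac12,\pm\frac12)$. The third set thus lies in a strip of bounded width. ∎

## 6. Proof of Proposition 2.3

**Reader's Guide.** A column of $K_n^{-1}$ solves $Kf=\delta_w$ with zero values on the rows $q=0$ and $q=n+1$. We start from the full-plane solution and cancel its values on these rows by Hermite interpolation. The correction is small at the center because the interpolation contour can be moved away from the unit circle.

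### 6.1. The transfer matrix

For $\xi\in\mathbb C^2$, put $\langle\xi\rangle_{pq}=\xi_1+(-1)^{p+q}\xi_2$. Note that $t_{pq}/t_{p,q+1}=\kappa+(-1)^{p+q}s$. Substituting $f(p,q)=\zeta^p\langle\xi^{(q)}\rangle_{pq}$ into (2.4) gives
$$(Kf)(p,q)=t_{p,q+1}\,\zeta^{p-1}\big\langle D(\zeta)\big(\xi^{(q+1)}-T(\zeta)\xi^{(q)}\big)\big\rangle_{pq}, \tag{6.1}$$
where
$$D(\zeta)=\begin{pmatrix}1+\zeta&0\\0&1-\zeta\end{pmatrix},\qquad T(\zeta)=\begin{pmatrix}\kappa\frac{\zeta-1}{\zeta+1}&s\\-s&-\kappa\frac{\zeta+1}{\zeta-1}\end{pmatrix}.$$
We have $\det T=-1$ and $\operatorname{tr}T=-4\kappa/(\zeta-\zeta^{-1})$. Both $T$ and $T^{-1}$ are finite at $\infty$, and their only poles are simple ones at $\pm1$.

For $\rho>1$, the domain $\mathcal A_\rho=\{\zeta:|\zeta-\zeta^{-1}|<2\rho\}$ is bounded, stays away from $0$, and contains the unit circle. On $\mathcal A_\kappa$ we have $|\operatorname{tr}T|>2$, so the eigenvalues are $\eta$ and $-1/\eta$ with $|\eta|>1$. The function $\eta$ is meromorphic there. Its only poles are simple ones at $\pm1$, with residue $-2\kappa$, and
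$$(\zeta^2-1)\eta(\zeta)\to\mp4\kappa\quad\text{as }\zeta\to\pm1. \tag{6.2}$$

The spectral projections $\Pi_+=(T+\eta^{-1}I)/(\eta+\eta^{-1})$ and $\Pi_-=I-\Pi_+$ are analytic on $\mathcal A_\kappa$, with
$$\Pi_+(-1)=\operatorname{diag}(1,0),\qquad\Pi_+(1)=\operatorname{diag}(0,1).$$
It follows that $\Pi_-D^{-1}$ and $\eta^{-1}\Pi_+D^{-1}$ are analytic there too.

Write $n+1=2N+\tau$ with $\tau\in\{0,1\}$, and put
$$Q(\zeta)=(\zeta^2-1)^ND(\zeta)^\tau\,T(\zeta)^{N+\tau}.$$
For $z\ne\pm1$ and $\xi\in\mathbb C^2$, define
$$\psi^\pm_{z,\xi}(p,q)=\Big(\operatorname*{Res}_{\zeta=1}+\operatorname*{Res}_{\zeta=-1}\Big)\frac{\zeta^p}{z-\zeta}\big\langle\Pi_\pm(\zeta)T(\zeta)^qQ(\zeta)^{-1}Q(z)\xi\big\rangle_{pq}. \tag{6.3}$$

**Lemma 6.1.** *We have $K\psi^\pm_{z,\xi}=0$. The function $\psi^+_{z,\xi}$ vanishes on the row $q=0$, and $\psi^-_{z,\xi}$ vanishes on the row $q=n+1$. For $0\le p\le n$ and all $q$,*
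$$\psi^+_{z,\xi}(p,q)+\psi^-_{z,\xi}(p,q)=z^p\langle T(z)^q\xi\rangle_{pq}.$$

*Proof.* The first claim follows from (6.1), on writing the residues as contour integrals. The vanishing claims hold because both
$$\Pi_+Q^{-1}=\big((\zeta^2-1)\eta\big)^{-N}\eta^{-\tau}\Pi_+D^{-\tau}$$
and
$$\Pi_-T^{n+1}Q^{-1}=\big((1-\zeta^2)\eta\big)^{-N}\Pi_-D^{-\tau}$$
are analytic at $\pm1$.

In the sum $\psi^++\psi^-$ the projections disappear. For $0\le p\le n$, what remains is rational in $\zeta$, has poles only at $\pm1$ and $z$, and is $O(\zeta^{p-n-2})=O(\zeta^{-2})$ at infinity. Its residues therefore sum to zero. The residue at $z$ is $-z^p\langle T(z)^q\xi\rangle_{pq}$. ∎

### 6.2. The center: Proof of part (i)

Fix $w=w_{p_0q_0}$, and set
$$\sigma(z)=\frac{z^{1-p_0}}{t_{p_0,q_0+1}}D(z)^{-1}\binom10,\qquad\xi_\pm(z)=\mp T(z)^{-q_0-1}\Pi_\pm(z)\sigma(z).$$
Define
$$G(b_{pq},w)=\oint_{|z|=1}z^p\big\langle T(z)^q\xi_\pm(z)\big\rangle_{pq}\frac{dz}{2\pi\mathrm iz},$$
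using $\xi_-$ for $q>q_0$ and $\xi_+$ for $q\le q_0$. By (6.1), $KG=I$.

The integrands are analytic on $\mathcal A_\kappa$. Near the unit circle they are bounded by $C|z|^{p-p_0}e^{-c|q-q_0|}$. Moving the circle slightly shows that $G$ decays exponentially, so it is bounded on $\ell^2$. Equation (3.1) with $A=0$ gives $K^*K\ge4(\kappa-1)I$. Thus $K$ is injective and $G=K^{-1}$.

Now let $w$ be within distance $\delta n$ of the center, with $\delta<\frac14$. On the unit circle, $\|T^{\pm1}\|$ and $|\sigma|$ are at most $C/|z^2-1|$. In the product $Q(z)\xi_\pm(z)$, the exponent of $T$ has modulus at most $\delta n+1$. Hence
$$|Q(z)\xi_\pm(z)|\le C^{\delta n+2}\,2^N\qquad(|z|=1,\ z\ne\pm1), \tag{6.4}$$
with $C$ independent of $\delta$.

Fix $1<\rho<\kappa$. We have $\Pi_+(z)\xi_-(z)=\Pi_-(z)\xi_+(z)=0$. So for $\psi^+_{z,\xi_-}$ and $\psi^-_{z,\xi_+}$, the expression in (6.3) has no pole at $\zeta=z$. The two residues can then be replaced by $(2\pi\mathrm i)^{-1}$ times the integral over $\partial\mathcal A_\rho$. By (6.4), these functions are bounded in $z$, and we may define
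$$U=\oint_{|z|=1}\big(\psi^+_{z,\xi_-(z)}+\psi^-_{z,\xi_+(z)}\big)\frac{dz}{2\pi\mathrm iz}.$$
By Lemma 6.1, $KU=0$, and $U$ agrees with $G(\cdot,w)$ for $0\le p\le n$ on the rows $q=0$ and $q=n+1$. Therefore
$$K_n^{-1}(\cdot,w)=G(\cdot,w)-U\quad\text{on }\mathsf A_n.$$

On $\partial\mathcal A_\rho$ we have $|\zeta^2-1|=2\rho|\zeta|$. The quantities $|\zeta|^{\pm1}$, $\|T^{\pm1}\|$, $\|D^{-1}\|$, $\|\Pi_\pm\|$ and $|z-\zeta|^{-1}$ are all bounded there. If $b_{pq}$ is also within distance $\delta n$ of the center, it follows that
$$\|\zeta^pT(\zeta)^qQ(\zeta)^{-1}\|\le C^{\delta n+2}(2\rho)^{-N}.$$
Combining this with (6.4) gives $|U(p,q)|\le C^{\delta n+2}\rho^{-N}$. Since $N\ge n/2$, this is at most $e^{-cn}$ for small $\delta$. ∎

### 6.3. Opposite sides: Proof of part (ii)

Keep $n$ fixed and let $z\to1$. Let $v=(1,v_2)$ be the eigenvector of $T(z)$ with eigenvalue $-1/\eta(z)$. The second row of $T$ gives
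$$\frac{v_2}{z-1}\to-\frac s{2\kappa}.$$
Take $\xi=T(z)^{-n-1}v$ and $f=\psi^+_{z,\xi}$. By Lemma 6.1, $Kf=0$, $f(p,0)=0$, and $f(p,n+1)\to1$ for $0\le p\le n$.

We compute $f$ on the row $q=1$. By (6.2),
$$\tilde v:=Q(z)\xi=\big((1-z^2)\eta(z)\big)^ND(z)^\tau v=(4\kappa+o(1))^ND(z)^\tau v.$$
The matrix
$$\Pi_+TQ^{-1}=\eta^{1-\tau}\big((\zeta^2-1)\eta\big)^{-N}\Pi_+D^{-\tau}$$
has simple poles at $-1$ and $1$. Up to sign, its residues there are $(2\kappa)^{1-\tau}(4\kappa)^{-N}$ times $\operatorname{diag}(1,0)$ and $\operatorname{diag}(0,1)$, respectively. Thus, for one choice of sign,
$$|f(p,1)|=(2\kappa)^{1-\tau}(4\kappa)^{-N}\Big|\frac{\tilde v_1}{z+1}\pm\frac{\tilde v_2}{z-1}\Big|\longrightarrow\begin{cases}\kappa\mp s,&\tau=0,\\1,&\tau=1.\end{cases}$$
In every case the limit is at least $e^{-|\theta|}$.

Take $z$ close to $1$ and restrict $f$ to $\mathsf A_n$. Then $K_nf$ is supported on the $n$ white vertices of the top side, and its entries are bounded by $C$. Since $f=K_n^{-1}(K_nf)$, one of these vertices, $w^*$, satisfies $|K_n^{-1}(b_{01},w^*)|\ge c/n$. Finally, the equations at the white vertices of the bottom side read
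$$K_n^{-1}(b_{p1},w^*)=-K_n^{-1}(b_{p-1,1},w^*).$$
The same bound therefore holds for every $p$. ∎
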